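# Cutoff within a phase for the Ising model on random regular graphs at every low temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $d\ge3$ and $\beta>\beta_c(d)$. We prove that Ising Glauber dynamics on a random $d$-regular graph, started from all plus, reaches the plus phase with cutoff after $(1+o(1))\,n\log n/(2\gamma)$ updates. The constant $\gamma$ is a relaxation rate on the infinite tree. The best previous bound covering all $\beta>\beta_c$ was $n^{3/2+o(1)}$ updates.

## 1. The result

Let $G=(V,E)$ be a uniformly random $d$-regular graph on $n$ vertices. On $\{\pm1\}^V$ put
$$\mu(\sigma)\propto\exp\Big(\beta\sum_{uv\in E}\sigma_u\sigma_v\Big),\qquad M=\sum_v\sigma_v,\qquad \mu^+=\mu(\,\cdot\mid M\ge0).$$
The critical point is defined by $(d-1)\tanh\beta_c=1$. Let $P_t$ be the heat-bath semigroup in which each vertex is updated at rate one. Let $\nu_t$ be the law at time $t$ started from all plus.

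Let $\pi$ be the plus Gibbs measure on the $d$-regular tree $\mathbb T$, with root $o$. For the dynamics on $\mathbb T$, define
$$\chi(t)=\sum_{w\in\mathbb T}\operatorname{Cov}_\pi(\sigma_o,P_t\sigma_w).$$

**Theorem 1.** Fix $d\ge3$ and $\beta>\beta_c$. The limit $\gamma=-\lim_{t\to\infty}t^{-1}\log\chi(t)$ exists and lies in $(0,1]$. Put $t_n=\log n/(2\gamma)$. For every $\varepsilon\in(0,1)$, with probability tending to one over $G$,
$$\|\nu_t-\mu^+\|_{TV}\ge1-\varepsilon\quad\text{for } t\le(1-\varepsilon)t_n,$$
$$\|\nu_t-\mu^+\|_{TV}\le\varepsilon\quad\text{for }(1+\varepsilon)t_n\le t\le n.$$

The same cutoff holds for convergence to $\mu$ from the equal mixture of all plus and all minus. It also holds for the censored chain of [1] started from all plus. In discrete time the cutoff is at $nt_n$ updates.

**Previous results.** For $\beta<\beta_c$, Mossel and Sly [2] proved mixing in $O(n\log n)$ updates. For $\beta>\beta_c$, worst-case mixing is exponentially slow [3], and the following was known about mixing within a phase.

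- Gheissari and Sinclair [4] proved an $O(n\log n)$ bound from all plus for sufficiently large $\beta$.
- Gheissari, Sly and Sohn [5] treated biased initial states for $\beta\gtrsim(\log d)/d$. Paliy and Sohn [6] and Li and Sly [7] reached $\beta=C/d$ for large $C$.
- Galanis and Štefankovič [8] covered all $d\ge3$ and $\beta>\beta_c$, with $n^{3/2+o(1)}$ updates. Their work also gives inverse-polynomial accuracy and treats other models, which we do not address.

Theorem 1 gives the optimal order throughout the low-temperature regime, together with the sharp constant. Cutoff on general bounded-degree graphs is known at sufficiently high temperature [9]. To my knowledge, it was not known on random regular graphs for any $\beta>\beta_c$.

**Method.** Ding, Lubetzky and Peres [1] proved cutoff within a phase on the complete graph. Their chain does not contract globally. It does contract above a barrier placed below the stable fixed point, and monotonicity keeps it above that barrier. The linearized decay rate, followed down to the scale of equilibrium fluctuations, then determines the cutoff time from all plus.

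Our argument resembles theirs, with the barrier imposed on the messages of the tree recursion rather than on the magnetization. The magnetization is no longer a Markov chain. In its place we track an external field $h$ for which the Ising measure with field $h$ stochastically bounds $\nu_t$. After a burn-in of length $o(\log n)$, this field decays at rate $\gamma$ in both the upper and the lower bound.

## 2. Conventions

Constants $c,C>0$ depend only on $d,\beta$, and $n$ is large. Put
$$b=d-1,\quad L=\lceil\log\log n\rceil,\quad r=L^2,\quad s=\lceil(\log L)^{1/5}\rceil,\quad p=\log^2n,\quad h_0=p/n.$$
A quantity is *negligible*, written $\mathrm{negl}$, if it is $O(n^{-K})$ for every $K$, uniformly in the vertices, fields and test functions involved. Note that $e^{-p}$ is negligible and that $\exp(L^{O(1)})=n^{o(1)}$.

Write $N_j(\Lambda)$ for the vertices within distance $j$ of $\Lambda$. We identify vertex sets with induced subgraphs. Put $\nabla_vg(\sigma)=g(\sigma^{v,+})-g(\sigma^{v,-})$, where $\sigma^{v,\pm}$ has the spin at $v$ set to $\pm1$.

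For $h\in[0,\infty]^V$ let $\mu_h\propto e^{\langle h,\sigma\rangle}\mu$, with covariance $\operatorname{Cov}_h$. An infinite field pins a spin to $+$, and a scalar $h$ means a constant field. The heat-bath Dirichlet form is
$$\mathcal E(f,g)=\sum_v\mu_h(\theta_v\nabla_vf\,\nabla_vg),$$
where $\theta_v$ is the product of the two conditional probabilities at $v$. For bounded fields, $\theta_v\ge c$.

Write $\xi\preceq_\eta\xi'$ if $\xi(g)\le\xi'(g)+\eta$ for every increasing $g$ with values in $[0,1]$. We omit $\eta$ when it is zero. Heat-bath updates preserve this relation. We freely use the FKG inequality, monotonicity in $h$, and the monotone coupling by Poisson rings with uniform marks.

We also use the **Peres–Winkler inequality** [10]. If the initial law has increasing density with respect to the stationary measure, then the density stays increasing under any sequence of updates, and omitting updates makes the final law stochastically larger. The symmetric statement holds for decreasing densities. The omissions may depend on the ring times. In particular, $\nu_t$ decreases stochastically in $t$.

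A *chain* is a time-ordered sequence of rings in which consecutive rings occur at equal or adjacent vertices. Information travels only along chains. A union bound gives
$$\mathbb P(\text{a chain of $j$ rings in }[0,t]\text{ starts, or ends, at }v)\le(Ct/j)^j.\tag{1}$$

## 3. Estimates on near-trees

Let $F(x)=\operatorname{artanh}(\tanh\beta\tanh x)$. Its derivative is even, decreases on $[0,\infty)$, and is at most $\tanh\beta$. Also $\log F'$ is Lipschitz. Let $x_*>0$ solve $x_*=bF(x_*)$. By concavity we can fix a *barrier* $x_0\in(0,x_*)$ such that
$$\kappa:=F'(x_0)<1/b,\qquad bF(x_0)>x_0.$$

A *near-tree* is a finite connected graph $H$ with degrees at most $d$ and at most one cycle. Fields $(y_u)$ on $H$ are *admissible* if $y_u\ge(d-\deg_Hu)F(x_0)$ for every $u$. Let $\pi_H$ be the Ising measure on $H$ with fields $(d-\deg_Hu)F(x_*)$.

If $H$ is a tree, $\pi_H$ is a marginal of $\pi$. Otherwise it is within a constant factor of $\pi_{H-e}$ for any edge $e$ of the cycle.

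**Lemma 2.** Let $H$ be a near-tree.

(a) For admissible fields and connected $\Lambda\subset H$, the oscillation of $\mathbb E[\sigma_w\mid\sigma_\Lambda]$ is at most $C\kappa^{\operatorname{dist}(w,\Lambda)}$. In particular, $\operatorname{Cov}(\sigma_u,\sigma_w)\le C\kappa^{\operatorname{dist}(u,w)}$.

(b) The dynamics for $\pi_H$, or for $\pi_H$ conditioned on at most $d+1$ spins, has spectral gap at least $c$ and satisfies
$$\|P_{L^2}\varphi\|_p\le\|\varphi\|_{1+1/p}.\tag{2}$$
If $0\le\varphi\le e^m$ has mean one and $m\ge2$, then
$$\|P_t\varphi-1\|_p\le e^{-ct}\qquad\text{for }t\ge C\log(mp).\tag{3}$$

(c) If $H$ is a ball of radius $\rho\ge1$, then for arbitrary fields
$$\mathbb E|g-\mathbb Eg|\le e^{C\rho}\sum_{u\text{ unpinned}}\mathbb E|\nabla_ug|.$$

*Proof.* (a) By taking limits, assume the fields are finite. Weitz's theorem [11] identifies the conditional marginal at $w$ with the root marginal on the tree of self-avoiding walks from $w$. Walks are stopped and pinned on hitting $\Lambda$ or closing a cycle. At most two walks hit $\Lambda$, and at most two close a cycle. By induction, a subtree without pinned leaves has cavity field at least $bF(x_0)\ge x_0$.

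Vary the contribution of one $\Lambda$-leaf from $-\beta$ to $\beta$. The derivative of the root field is $\prod_jF'(z_j)$, where the $z_j\ge-b\beta$ are the cavity fields along the path to the root. At all but three steps,
$$z_{j+1}\ge(b-1)F(x_0)+F(z_j),$$
and hence $(x_0-z_{j+1})_+\le\tanh\beta\,(x_0-z_j)_+$. Thus $\sum_j(x_0-z_j)_+\le C$. Since $F'(z)\le\kappa e^{C(x_0-z)_+}$, the claim follows.

(b) Martinelli, Sinclair and Weitz [12, Theorem 1.2] proved that, at every temperature, complete $b$-ary trees with plus boundary satisfy
$$\operatorname{Ent}(f^2)\le C\sum_v\mathbb E(\nabla_vf)^2$$
uniformly in the depth. This inequality passes to limits, products, marginals and bounded changes of density. Joining two infinite $b$-ary trees by an edge gives it for $\pi$, and hence for all the measures in (b).

It implies the gap and hypercontractivity [13]: $\|P_t\varphi\|_{q'}\le\|\varphi\|_q$ whenever $q'-1\le e^{ct}(q-1)$. This gives (2). For (3), note that $\|\varphi\|_{1+1/m}\le e$. Apply hypercontractivity up to $L^2$, then the gap, then hypercontractivity up to $L^p$, each for time $t/3$.

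(c) We use the cutwidth argument of [14]. Order the vertices by depth-first search of a breadth-first spanning tree. Each initial segment has $O(\rho)$ outgoing edges. Change one sample into an independent sample, one coordinate at a time in this order. Each intermediate configuration has density at most $e^{C\rho}$ with respect to the Ising measure. Now use the triangle inequality. ∎

For a directed edge $(w,u)$, consider the non-backtracking walks of lengths $1,\dots,k$ that begin with it. If their endpoints are distinct and differ from $w$, they form a *$k$-branch* with root $u$. Give each leaf the value $\pm\infty$ according to its spin. Give every other vertex the sum of $F$ over its children's values. The value at $u$ is the *message*. The branch is *bad* if its message is less than $x_0$, which is a decreasing event.

**Lemma 3.** For $k\ge k_0$, a $k$-branch of $\mathbb T$ is bad with $\pi$-probability at most $\exp(-e^{ck})$, given either value of $\sigma_w$. For a branch in a near-tree $H$, the $\pi_H$-probability is at most $C\exp(-e^{ck})$.

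*Proof.* Let $\epsilon_k$ be the larger of the two conditional probabilities. Under the plus measure on the $b$-ary tree rooted at $u$, the message $m$ satisfies $\mathbb E\tanh m=\tanh x_*$. Also $m$ is at most its all-plus value, which decreases to $x_*$. So $m\to x_*$ in probability. Attaching $\sigma_w$ changes the density by a bounded factor, and therefore $\epsilon_k\to0$.

The $J$-fold iterate of $bF$ at $x_0$ tends to $x_*$. A single value $J$ levels below the root affects the root by at most $2b\beta(\tanh\beta)^J$. Hence, for a large fixed $J$, a bad $(k+J)$-branch contains two bad $k$-branches at that level. These are independent given the spins above them, so $\epsilon_{k+J}\le b^{2J}\epsilon_k^2$. Iteration proves the first claim. For the second, delete a cycle edge that is not in the branch. ∎

**Lemma 4.** The limit $\gamma\in(0,1]$ exists, and $-\chi'(t)=e^{-(\gamma+o(1))t}$.

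*Proof.* The covariance $\operatorname{Cov}(\sigma_u,P_t\sigma_w)$ is nonnegative and has derivative $-\mathcal E(\sigma_u,P_t\sigma_w)\le0$. Under $\pi_H$ or $\pi$, Lemma 2 bounds it by both $C\kappa^{\operatorname{dist}(u,w)}$ and $e^{-ct}$. A weighted geometric mean gives some $\kappa_1<1/b$ with
$$\operatorname{Cov}(\sigma_u,P_t\sigma_w)\le Ce^{-ct}\kappa_1^{\operatorname{dist}(u,w)}.\tag{4}$$
Thus $\chi$ decays exponentially.

Put $J_t=\sum_w\nabla_oP_t\sigma_w$. The sums here and below converge by (1). By reversibility,
$$-\chi'(t+t')=\sum_{u,w}\pi(\theta_u\,\nabla_uP_{t'}\sigma_o\,\nabla_uP_t\sigma_w)=\pi(\theta_oJ_{t'}J_t).$$
The last step applies, for each $u$, an automorphism exchanging $u$ and $o$. By Cauchy–Schwarz, $-\chi'$ is log-convex, so it has an exponential rate $\gamma$. Since $J_0=2$,
$$-\chi'(t)\asymp\pi(J_t)\ge2e^{-t},\tag{5}$$
where the inequality comes from the event that $o$ does not ring. Hence $\gamma\le1$. Finally, $\chi(t)=\int_t^\infty(-\chi')$ shows that $\gamma>0$ and that $\chi$ has the same rate. ∎

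## 4. The random graph

Let $\mathcal G$ be the increasing event that no $r$-branch of $G$ is bad. Call $v$ *regular* if $N_{2L^5}(v)$ is a tree. Put $m_*=\tanh(x_*+F(x_*))$.

**Lemma 5.** With probability tending to one:

(i) every ball of radius $\frac15\log_bn$ has at most one cycle;

(ii) only $n^{o(1)}$ vertices are not regular;

(iii) $\mu^+(\mathcal G^c)+\mu^+(|M-m_*n|>Cn^{3/4})\le e^{-\log^3n}$.

*Proof.* Part (i) is [15, Lemma 2.1]. For the rest, use the configuration model, which is simple with probability bounded below. A vertex fails to be regular with probability at most $e^{CL^5}/n$, which gives (ii).

The *type* of a spin configuration and a pairing is the empirical law $q$ of the spin pair on a directed edge. There are polynomially many types. By Stirling's formula, the expected contribution of type $q$ to the partition function $Z$ is at most $n^Ce^{n\Phi(q)}$, where
$$\Phi(q)=\tfrac d2\big(\mathsf H(q)+\beta\,\mathbb E_q[\sigma\sigma']\big)-b\,\mathsf H(\bar q).$$
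Here $\mathsf H$ is entropy and $\bar q$ is the one-spin marginal.

For a fixed mean spin $m\in(-1,1)$, $\Phi$ has negative second derivative in its remaining parameter. Its maximizer is
$$q_x(\sigma,\sigma')\propto e^{\beta\sigma\sigma'+x(\sigma+\sigma')},\qquad m=\tanh(x+F(x)).$$
The derivative of this maximum in $m$ is $-dx+b\operatorname{artanh}m=bF(x)-x$. So $\Phi$ has exactly two maximizers, $q_{\pm x_*}$. They are nondegenerate because $bF'(x_*)<1$. Call the maximum $\Phi_*$. Types farther than $n^{-1/4}$ from both maximizers contribute at most $n^Ce^{n\Phi_*-c\sqrt n}$ to $\mathbb EZ$.

Now condition on a type within $n^{-1/4}$ of $q_{x_*}$, and expose one $r$-branch. This takes $n^{o(1)}$ steps. At each step the law of the next spin is within a factor $1+O(n^{-1/4})$ of the transition law of $\pi$. By Lemma 3, the probability of finding a bad branch is at most $2\exp(-e^{cr})\le e^{-\log^4n}$.

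Ruozzi [16] proved that the partition function of a binary ferromagnet is at least its Bethe approximation. Using $q_{x_*}$ on every edge gives $Z\ge e^{n\Phi_*}$ for every simple $d$-regular graph. A union bound over types and branches, followed by Markov's inequality, proves (iii). ∎

From now on, fix a graph with these three properties. Call a field $h\ge0$ *positive* if $h_v\ge h_0$ for all but $\sqrt n$ vertices. For such a field put $h^\flat_v=h_0\mathbf 1\{h_v\ge h_0\}$.

**Lemma 6.** Let $h$ be positive. Let $K$ be a random sequence of zero-field updates, chosen independently of the spins, with expected length at most $n^3$. Then
$$\|\mu_{h^\flat}-\mu^+\|_{TV}\le n^{-1/5},\qquad\|\mu^+K-\mu^+\|_{TV}=\mathrm{negl},\qquad\mu_hK(\mathcal G^c)=\mathrm{negl}.$$

*Proof.* The weight $e^{\langle h^\flat,\sigma\rangle}$ is at most $e^p$ everywhere and at most $2$ on $\{M\le0\}$. On $\{|M-m_*n|\le Cn^{3/4}\}$ it equals $e^{m_*p}(1+O(pn^{-1/4}))$. With Lemma 5(iii), this proves the first claim. It also shows that $\mu_{h^\flat}\le e^p\mu^+$ apart from negligible mass.

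One update moves $\mu^+$ by at most $C\mu^+(M\le2)$ in total variation. Hence $\|\mu^+K-\mu^+\|_{TV}\le Cn^3e^{-\log^3n}$. Finally,
$$\mu_hK(\mathcal G^c)\le\mu_{h^\flat}K(\mathcal G^c)\le e^p\mu^+K(\mathcal G^c)+\mathrm{negl}=\mathrm{negl}.\qquad∎$$

**Collars.** Let $\Lambda$ be connected with diameter $o(\log n)$, and let $\ell,k\le L^{O(1)}$. By Lemma 5(i), we can choose $\ell'\in\{\ell,\ell+k\}$ such that $N_{\ell'}(\Lambda)$ and $N_{\ell'+k}(\Lambda)$ have the same number of cycles. The *$(\ell,k)$-collar* of $\Lambda$ is the pair
$$H=N_{\ell'}(\Lambda),\qquad B=N_{\ell'+k-1}(\Lambda).$$
The edges leaving $H$ lead to disjoint $k$-branches, whose leaves form the outer boundary of $B$. Given $\sigma_{B^c}$, the law on $H$ is an Ising measure in which a branch with message $m$ contributes the field $F(m)$. If no branch is bad, these fields are admissible.

**Lemma 7.** Take an $(\ell,r)$-collar with $\ell/\log(2|\Lambda|)\to\infty$. For $\sigma\in\mathcal G$, the marginals on $\Lambda$ of $\mu(\cdot\mid\sigma_{B^c})$ and $\pi_H$ are within a factor $2$ of each other.

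*Proof.* The two admissible field vectors differ only at distance $\ell'$ from $\Lambda$, and by at most $C$ at each vertex. Interpolate linearly between them. The derivative of $\log\mathbb P(\sigma_\Lambda=\tau)$ in the field at $w$ is $\mathbb E[\sigma_w\mid\sigma_\Lambda=\tau]-\mathbb E\sigma_w$. By Lemma 2(a), the total change is at most $C|\Lambda|(b\kappa)^\ell=o(1)$. ∎

Consequently, for a probability measure $\xi$ and an event $\mathcal A$ determined by $\Lambda$,
$$\xi(\mathcal A)\le C\pi_H(\mathcal A)+\xi(\mathcal G^c)\tag{6}$$
in either of two cases:

- $|\nabla_v\log(\xi/\mu)|\le1/|B|$ for all $v$;
- $\xi/\mu$ is increasing and $\mathcal A$ is decreasing.

To see this, condition on $\sigma_{B^c}$, and use FKG in the second case.

## 5. Contraction above the barrier

For increasing $g$, put $I_h(g)=\sum_{v:\,h_v<\infty}\mu_h(\nabla_vg)$. The next proof resamples a ball and examines only its centre, as in [2]. An inequality of similar form is used for the random-cluster model in [17].

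**Lemma 8.** There is a constant $A_1$ with the following property. Let $k_0\le k\le r$, and let $\mathcal B_v$ be the event that some $k$-branch inside $N_{A_1k}(v)$ is bad. For every $h\in[0,\infty]^V$ there are functions $0\le\psi_v\le2\cdot\mathbf 1_{\mathcal B_v}$, determined by $N_{A_1k}(v)$, such that every increasing $g$ satisfies
$$\operatorname{Cov}_h(g,M)\le e^{Ck}I_h(g)+2\sum_v\operatorname{Cov}_h(g,-\psi_v).\tag{7}$$

*Proof.* Take the $(\ell,k)$-collar of $\{v\}$ with $\ell=(A_1-2)k$, and put $\phi_v=\mu_h(\sigma_v\mid\sigma_{B^c})$. This is a function of the branch messages computed with the field $h$, which are at least the zero-field messages. Define $\tilde\phi_v$ by replacing each such message $m$ by $\max(m,x_0)$. Then $\psi_v=\tilde\phi_v-\phi_v$ has the stated bounds.

The truncated fields are always admissible. So Lemma 2(a) gives $|\nabla_u\tilde\phi_v|\le C\kappa^\ell$, and this gradient vanishes if $\operatorname{dist}(u,v)>\ell+2k$. For large $A_1$,
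$$\sum_v|\nabla_u\tilde\phi_v|\le Cb^{2k}(b\kappa)^\ell\le1.$$
Thus $M/2-\sum_v\tilde\phi_v$ is increasing, and FKG gives $\sum_v\operatorname{Cov}_h(g,\tilde\phi_v)\le\frac12\operatorname{Cov}_h(g,M)$.

By Lemma 2(c),
$$\operatorname{Cov}_h(g,\sigma_v-\phi_v)\le\mu_h\big|g-\mu_h(g\mid\sigma_{B^c})\big|\le e^{Ck}\sum_{u\in B,\ h_u<\infty}\mu_h(\nabla_ug).$$
Now sum the identity $\sigma_v=(\sigma_v-\phi_v)+\tilde\phi_v-\psi_v$ over $v$ and take covariances with $g$. ∎

This yields a version of Holley's criterion that needs checking only at typical configurations.

**Lemma 9.** Let $h\le1$ be a positive field, and let $\xi\propto f\mu$ with $f>0$.

(a) The covariance matrix of $\mu_h$ has operator norm $n^{o(1)}$.

(b) If $\nabla_v\log f\le2h_v$ for all $v$ outside a $\xi$-negligible event, then $\xi\preceq_{\mathrm{negl}}\mu_h$.

(c) If $\nabla_v\log f\ge2h_v$ for all $v$ outside such an event, and $\mu^+\preceq_{2n^{-1/5}}\xi$, then $\mu_h\preceq_{4n^{-1/5}}\xi$.

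*Proof.* Use (7) with $k=r$. Then $e^{Cr}=n^{o(1)}$, and every $\psi_v$ vanishes on $\mathcal G$. Taking $g=\sigma_v$ bounds the row sums of the covariance matrix, whose entries are nonnegative. This proves (a).

We next show that the $\mu_h$-dynamics is within negligible distance of $\mu_h$ at time $n$, when started from all plus or from $\mu_{h^\flat}$. Its density with respect to $\mu_h$ is increasing in the first case and decreasing in the second. In both cases its law dominates $\mu_{h^\flat}$, so it gives negligible mass to $\mathcal G^c$.

Let $u(t)$ be the absolute difference between the mean of $M$ at time $t$ and $\mu_h(M)$. Applying (7) to the density or to its negative gives
$$u(t)\le-n^{o(1)}u'(t)+\mathrm{negl}.$$
So $u(n)$ is negligible. It bounds the total variation distance, because the two laws are stochastically ordered.

Now run the stationary heat-bath chain of $\xi$ for time $n$. Except with negligible probability, it makes no update from the exceptional event. For (b), couple it below the $\mu_h$-dynamics started from all plus.

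For (c), couple it above the $\mu_h$-dynamics started from the same configuration. Lemma 6 gives $\mu_{h^\flat}\preceq_{3n^{-1/5}}\xi$. Monotonicity and the convergence from $\mu_{h^\flat}$ finish the proof. ∎

## 6. Burn-in

Put $\alpha=e^{-L^6}$.

**Proposition 10.** There is $t_*=o(\log n)$ such that $\nu_{t_*}\preceq_{o(1)}\mu_\alpha$.

Using (7) with $k=r$ would take too long. We use a much smaller $k$, pay for bad branches by pinning rare independent balls to plus, and then remove the pins.

*Proof.* Set
$$R_j=L^6s^j,\qquad\lambda=e^{-R_4},\qquad k=\lceil A_2\log L\rceil.$$
By Lemma 3, we can choose the constant $A_2$ so that $\pi_H(\mathcal B_v)\le\lambda^3$ for every near-tree $H\supset N_{A_1k}(v)$. Note that $e^{Ck}=L^{O(1)}$. Put $U_v=N_{(d+2)R_0}(v)$. Write $\mu_{a,S}$ for the measure with field $a$ off $S$ and $\infty$ on $S$.

Properly colour $G$ with $d+1$ colours. A *sweep* consists of $d+1$ time slots of length $R_5$, with only colour $i$ updated in slot $i$. It refreshes each vertex independently with probability $1-e^{-R_5}$.

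Let $K$ be the kernel of $R_0$ sweeps. Its adjoint $K^*$ in $L^2(\mu)$ uses the reverse colour order. Both move information a distance at most $(d+1)R_0$.

### Step 1: bad branches disappear

Let $\mathcal A_v=\{K^*\mathbf 1_{\mathcal B_v}>\lambda\}$, a decreasing event determined by $U_v$. We claim that
$$\xi(\mathcal A_v)\le\xi(\mathcal G^c)+\mathrm{negl}\qquad\text{whenever $\xi/\mu$ is increasing.}\tag{8}$$

Work with $\pi_H$, where $H$ comes from the $(R_1,r)$-collar of $U_v$. Sample auxiliary Poisson rings on $[0,L^2]$, and keep those on chains ending in $N_{A_1k}(v)$. Assign a kept ring to sweep $j$ if the longest chain ending at it has length $j$. This preserves the order of updates at equal or adjacent vertices.

The kept updates therefore form a subsequence of those of $K^*$, unless a chain is longer than $R_0$ or a sweep misses a vertex of $U_v$. By (1), these failures have probability at most
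$$L^C(CL^2/R_0)^{R_0}+e^{CR_0-R_5}\le\lambda/2.$$

Apply Peres–Winkler to the initial law $\pi_H(\cdot\mid\mathcal A_v)$, and then use Hölder's inequality and (2):
$$\tfrac\lambda2\,\pi_H(\mathcal A_v)\le\pi_H(\mathbf 1_{\mathcal A_v}P_{L^2}\mathbf 1_{\mathcal B_v})\le\pi_H(\mathcal A_v)^{1-1/p}\lambda^{3/2}.$$
Thus $\pi_H(\mathcal A_v)\le e^{-p}$, and (6) proves (8).

### Step 2: lowering the field

A refresh gives minus with probability at least $c$, whatever the neighbouring spins are. So one sweep from all plus is dominated by $\mu_{a_0}$ for a large constant $a_0$.

Let $\lambda\le a\le a_0$ and $S\subset V$. Let $S'$ be the union of the balls $U_v$ over *centres* $v$ chosen independently with probability $1-e^{-8\lambda}$. We claim that, for $\delta=L^{-C}$ and $t=(R_0+1)(d+1)R_5$,
$$\mu_{a,S}P_t\preceq_{\mathrm{negl}}\mathbb E\,\mu_{(1-\delta)a,\,S\cup S'}.\tag{9}$$

We use two monotone semigroups. The thinning $\mathsf{Th}_u$ sets each spin off $S$ to minus, independently with probability $1-e^{-u}$. The sprinkling $\mathsf{Sp}_u$ sets each ball $U_v$ to plus, independently with probability $1-e^{-u}$.

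Couple one zero-field sweep from $\mu_{a,S}$ with a stationary sweep for $\mu_{a,S}$. Off $S$, the zero-field probability of plus is at most $1-c'a$ times the probability with field $a$. So the first chain can be kept below the second, with each refresh off $S$ also forced to minus by an independent coin of probability $c'a$. Given the coins and the set of refreshed vertices, the second chain still has law $\mu_{a,S}$. By Peres–Winkler, for $u=ca$ with $c$ small,
$$\mu_{a,S}P_t\preceq\mu_{a,S}\mathsf{Th}_uK.\tag{10}$$

We now interpolate, in the spirit of Aizenman and Grimmett [18]. Fix an increasing $g$ with values in $[0,1]$. For $\tau\in[0,1]$, let $h=h(\tau)$ equal $(1-\tau\delta)a$ off $S$ and $\infty$ on $S$. Put
$$g_\tau=\mathsf{Sp}_{8\lambda\tau}g,\qquad \Gamma_\tau=\mathsf{Th}_{(1-\tau)u}Kg_\tau,\qquad\Theta(\tau)=\mu_h(\Gamma_\tau).$$
Sample $Y\sim\mu_h$, apply $\mathsf{Th}_{(1-\tau)u}$ to get $Y'$, and apply $K$ to get $X$. Let $X^v$ be $X$ with $U_v$ set to plus, and put $\Delta_v=g_\tau(X^v)-g_\tau(X)\ge0$. Differentiation gives
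$$\Theta'(\tau)\ge-\delta a\operatorname{Cov}_h(\Gamma_\tau,M)+cu\,I_h(\Gamma_\tau)+8\lambda\sum_v\mathbb E\Delta_v.\tag{11}$$

We bound the covariance by (7). Take the $(L,r)$-collar of $N_{A_1k}(v)$, whose set $B$ has radius $O(L^2)$, and put $\bar\psi_v=\mu_h(\psi_v\mid\sigma_{B^c})$. We split $-\psi_v=-\bar\psi_v+(\bar\psi_v-\psi_v)$.

By monotonicity and Lemma 7, $\bar\psi_v\le\lambda$ on $\mathcal G$. The function $\sum_v\min(\bar\psi_v,\lambda)$ has gradients of size at most $\lambda e^{CL^2}=o(1)$, so adding $M/4$ to it gives an increasing function. By FKG,
$$\sum_v\operatorname{Cov}_h(\Gamma_\tau,-\bar\psi_v)\le\tfrac14\operatorname{Cov}_h(\Gamma_\tau,M)+\mathrm{negl}.\tag{12}$$

Next, $X^v$ does not depend on $Y_B$, while $\bar\psi_v-\psi_v$ has mean zero given $Y_{B^c}$. Hence
$$\operatorname{Cov}_h(\Gamma_\tau,\bar\psi_v-\psi_v)=\mathbb E[(\psi_v-\bar\psi_v)(Y)\Delta_v]\le2\,\mathbb E[\mathbf 1_{\mathcal B_v}(Y')\Delta_v],\tag{13}$$
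where we used $Y'\le Y$.

For $w\notin S$, the conditional probability that $Y'_w=+$, given the other spins of $Y'$, is at least $e^{-u}$ times the corresponding probability under $\mu_h$. This again follows from $Y\ge Y'$. If the constant in $u=ca$ is small enough, this is at least the corresponding probability under $\mu_{a/4}$. So $Y'$ has increasing density with respect to $\mu_{a/4}$, and also an increasing density $f$ with respect to $\mu$.

A sample from $K^*(x,\cdot)$ is an increasing function of independent uniform variables. Harris's inequality therefore gives
$$\mathbb P(Y'\in\mathcal B_v\mid X=x)=\frac{K^*(f\mathbf 1_{\mathcal B_v})(x)}{K^*f(x)}\le K^*\mathbf 1_{\mathcal B_v}(x).$$
The law of $X$ has increasing density and dominates $\mu_{a/4}K$. By (8) and Lemma 6, the right side of (13) is at most $2\lambda\,\mathbb E\Delta_v+\mathrm{negl}$. Combining this with (7) and (12),
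$$\operatorname{Cov}_h(\Gamma_\tau,M)\le2e^{Ck}I_h(\Gamma_\tau)+8\lambda\sum_v\mathbb E\Delta_v+\mathrm{negl}.$$

For $\delta=L^{-C}$ with $C$ large, (11) now gives $\Theta(0)\le\Theta(1)+\mathrm{negl}$. That is,
$$\mu_{a,S}\mathsf{Th}_uK\preceq_{\mathrm{negl}}\mu_{(1-\delta)a,S}K\,\mathsf{Sp}_{8\lambda}.$$
Omitting $K$ increases the right side. Setting $S'$ to plus is dominated by pinning $S'$ to plus. Together with (10), this proves (9).

Iterate (9) for $L^{O(1)}$ rounds. At a time $t=L^{O(1)}$ we obtain
$$\nu_t\preceq_{\mathrm{negl}}\mathbb E\,\mu_{a,S},\qquad\lambda/2\le a\le\lambda.\tag{14}$$
Here $S$ is a union of balls $U_v$ whose centres are chosen independently with probability at most $\lambda L^{O(1)}$.

### Step 3: removing the pins

Join two centres if their distance is at most $10R_3$. The probability of a component with at least $j=\lceil3\log n/R_4\rceil$ centres is at most $n(e^{CR_3}\lambda)^j=o(1)$. Fix a set of centres with no such component.

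For component $i$, let $S_i$ be its part of $S$, and put $W_i=N_{3R_2}(S_i)$. Add to $N_1(W_i)$ geodesics along a spanning tree of the component, obtaining a connected set $\Lambda_i$. Then
$$|S_i|\le e^{CR_0},\qquad|\Lambda_i|\le e^{CR_2},\qquad\operatorname{diam}\Lambda_i=O(jR_3)=o(\log n).$$
The sets $N_1(W_i)$ are disjoint. The $(R_3,r)$-collar $(H,B)$ of $\Lambda_i$ stays within distance $7R_3$ of the centres of component $i$, so it meets no other $S_{i'}$.

Call a time interval of length $R_1$ *good for $i$* if it contains no chain of length $R_2$ inside $W_i$. By (1), it fails to be good with probability at most $e^{CR_2}(C/s)^{R_2}\le e^{-R_2}$. Let $Q_i$ be the kernel of the updates in $W_i$ during an interval conditioned to be good. By time reversal, $Q_i$ is self-adjoint for both $\mu$ and $\pi_H$.

Run $\lceil3\log n/R_2\rceil+1$ intervals, which takes time $O(\log n/s)=o(\log n)$. With probability $1-o(1)$, every $i$ has two good intervals. Keep the updates in $W_i$ during its first two good intervals, and omit all other updates. By Peres–Winkler, the evolved law of $\mu_{a,S}$ is dominated, up to $o(1)$, by
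$$\xi=\mu_{a,S}\prod_iQ_i^2.$$

Let $\varphi_i$ be the indicator that $S_i$ is all plus, normalized to have $\pi_H$-mean one. Put $u_i=Q_i^2\varphi_i$. This function is strictly positive, since a good interval can refresh all of $S_i$ in colour order. We claim that
$$\|u_i-1\|_{L^p(\pi_H)}\le e^{-cR_1}.\tag{15}$$

Both $\varphi_i$ and $Q_i\varphi_i$ are determined by $N_{R_2}(S_i)$. On such functions, $Q_i$ agrees with the full dynamics on $H$ conditioned on the same good event. That conditioned kernel is at most $2P_{R_1}$. It differs from $P_{R_1}$ by at most $2e^{-R_2}$ in $L^p$ operator norm, because each fixed sequence of updates is an $L^p$ contraction.

Both functions have mean one and are bounded by $\exp(e^{CR_0})$. Since $R_1/R_0\to\infty$, (3) applies to both. It gives first $\|Q_i\varphi_i\|_p\le4$, and then $\|u_i-1\|_p\le e^{-cR_1}+8e^{-R_2}$. This proves (15).

Let $\mathcal C_i$ be the event that $|u_i-1|>e^{-cR_1/2}$ at $\sigma$ or at some single-site modification of $\sigma$. By (15), $\pi_H(\mathcal C_i)$ is negligible. By Cauchy–Schwarz, so is $\pi_H(u_i\mathbf 1_{\mathcal C_i})$.

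Since $a|B|=o(1)$, Lemmas 6 and 7 bound the marginal of $\mu_{a,S}$ on $\Lambda_i$ by $C\varphi_i\pi_H$, apart from negligible mass. Therefore
$$\xi(\mathcal C_i)=\mu_{a,S}(Q_i^2\mathbf 1_{\mathcal C_i})\le C\pi_H(u_i\mathbf 1_{\mathcal C_i})+\mathrm{negl}=\mathrm{negl}.$$

The density $\xi/\mu$ is proportional to
$$\exp\Big(a\sum_{v\notin\bigcup W_i}\sigma_v\Big)\prod_iQ_i^2\Big(\varphi_i\,e^{a\sum_{v\in W_i}\sigma_v}\Big).$$
The $i$th factor is determined by $N_1(W_i)$ and is within a factor $e^{a|W_i|}$ of $u_i$. Outside $\bigcup_i\mathcal C_i$, we therefore have
$$\nabla_v\log(\xi/\mu)\le Ce^{-cR_1/2}+a\,e^{CR_2}\le2\alpha\qquad\text{for all }v.$$
Lemma 9(b) gives $\xi\preceq_{\mathrm{negl}}\mu_\alpha$. With (14), this proves the proposition. ∎

## 7. The linear stage

Put $T=L^3$ and $e_{vw}=e^{-2T}d^{-2\operatorname{dist}(v,w)}$. For a field $h$, let $f_t=P_te^{\langle h,\sigma\rangle}$. By reversibility, $\mu_hP_t\propto f_t\mu$.

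**Lemma 11.** If $0\le h\le\alpha$, then everywhere $0\le\nabla_v\log f_T\le C\alpha e^{2dT}$ and
$$\Big|\nabla_v\log f_T-\sum_wh_w\nabla_vP_T\sigma_w\Big|\le\sum_wh_we_{vw}.$$

*Proof.* Couple chains $X^\pm$ from $\sigma^{v,\pm}$ up to time $t\le T$, and let $D$ be their final disagreement set. Tilt the law of the marked rings by $e^{\langle h,X^-_t\rangle}$, and write $\tilde{\mathbb E}$ for the tilted expectation. Then
$$\nabla_v\log f_t=\log\tilde{\mathbb E}e^\Delta,\qquad\Delta=2\sum_{w\in D}h_w.$$
This tilt is a Doob transform. A marked ring at time $t'$ that moves $X^-$ from $x$ to $x'$ has its intensity multiplied by $f_{t-t'}(x')/f_{t-t'}(x)$.

Suppose all these multipliers are at most $2$. Then $|D|$ is dominated by a Yule process of rate $2d$, hence by a geometric variable of mean $e^{2dT}$. Thus
$$\tilde{\mathbb E}e^{4\alpha|D|}\le1+C\alpha e^{2dT}.$$
It follows that $\nabla_v\log f_t\le C\alpha e^{2dT}=o(1)$. By continuity in $t$, the supposition holds up to time $T$, and all multipliers are $1+O(\alpha e^{2dT})$.

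Now take $t=T$. We have
$$\tilde{\mathbb E}\Delta\le\log\tilde{\mathbb E}e^\Delta\le\tilde{\mathbb E}[\Delta e^{2\alpha|D|}],\qquad\nabla_vP_T\sigma_w=2\mathbb P(w\in D).$$
It suffices to show that $\tilde{\mathbb P}(w\in D)$ and $\tilde{\mathbb E}[\mathbf 1_{w\in D}e^{2\alpha|D|}]$ are within $e_{vw}/2$ of $\mathbb P(w\in D)$.

Let $j=\operatorname{dist}(v,w)$, and let $A_3$ be a large constant. If $j>A_3T$, then (1) and Cauchy–Schwarz bound all three quantities by $2(CT/j)^{j/2}\le e_{vw}/2$.

If $j\le A_3T$, couple the tilted and untilted rings by thinning. They agree throughout $N_{L^4}(v)$ except with probability $\alpha e^{CL^4}$. By (1), rings outside this ball affect $w$ with probability at most $e^{-L^4}$ under either law. The three quantities thus differ by $O(e^{-L^4})$, whereas $e_{vw}\ge e^{-CT}$. ∎

The next lemma uses hypercontractivity on small balls, as in Lubetzky and Sly's proof of cutoff on lattices [19].

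**Lemma 12.** There are numbers $q_\pm=e^{-(\gamma+o(1))T}$ and a deterministic nonnegative matrix $(a_{vw})$ with the following properties.

(i) All its row sums are at most $e^{-cT}$. Its rows at regular vertices are rows of a symmetric nonnegative matrix whose row sums are at most $q_+$.

(ii) For every positive field $h\le\alpha$, outside a $\mu_hP_T$-negligible event,
$$\nabla_vP_T\sigma_w+e_{vw}\le a_{vw}\quad\text{for all }v,w,\tag{16}$$
$$\sum_w(\nabla_vP_T\sigma_w-e_{vw})\ge q_-\quad\text{for all regular }v.\tag{17}$$

*Proof.* For $\operatorname{dist}(v,w)>A_3T$, take $a_{vw}=2e_{vw}$, which suffices by the preceding proof.

For the remaining $w$, omitting all updates outside $N_{L^4}(v)$ changes $\nabla_vP_T\sigma_w$ by $O(e^{-L^4})$, uniformly in the configuration. Take the $(L^5,r)$-collar $(H,B)$ of $N_{L^4+1}(v)$. By Lemma 11, the first case of (6) applies to $\mu_hP_T$. By Lemma 6, this measure gives negligible mass to $\mathcal G^c$. So it suffices to prove the estimates for the dynamics on $H$, outside a $\pi_H$-negligible event. We work on $H$ from now on.

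*Upper bound.* Let $\rho=\lceil T/s\rceil$ and $U=N_\rho(v)$. Put
$$g=P_{T-L^2}\sigma_w,\qquad\bar g=\pi_H(g\mid\sigma_{U^c}),\qquad\varphi=g-\bar g.$$
A disagreement at $v$ must leave $U$ to affect $\bar g$. By (1),
$$|\nabla_vP_{L^2}\bar g|\le C(CL^2/\rho)^\rho=e^{-\omega(T)}.$$
For increasing $g$, conditioning on all spins except $u$ and using FKG gives $\pi_H(\nabla_ug)\le C\operatorname{Cov}_{\pi_H}(\sigma_u,g)$. Also $|\varphi|\le2$ and $n^{1/p}=O(1)$. Thus (2) and Lemma 2(c) give
$$\|P_{L^2}\varphi\|_p\le C(\pi_H|\varphi|+1/n)\le e^{C\rho}\sum_{u\in U}\operatorname{Cov}_{\pi_H}(\sigma_u,g)+C/n.$$
Apply Markov's inequality at both $\sigma^{v,+}$ and $\sigma^{v,-}$. Outside an event of probability $Ce^{-p}$,
$$\nabla_vP_T\sigma_w\le e^{C\rho}\sum_{u\in U}\operatorname{Cov}_{\pi_H}(\sigma_u,P_{T-L^2}\sigma_w)+e^{-\omega(T)}.\tag{18}$$

Define $a_{vw}$ as this bound plus $e_{vw}$. Since $\rho=o(T)$, (4) bounds the row sums by $e^{-cT}$.

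If $v$ is regular, $H$ is a ball in $\mathbb T$. We may then use the covariances of $\mathbb T$ in (18), at an additional cost $e^{-\omega(T)}$. The resulting $a_{vw}$ is a function of $\operatorname{dist}(v,w)$ alone. Its sum over $\mathbb T$ is at most
$$q_+:=e^{C\rho}\chi(T-L^2)+Ce^{-2T}.$$
Spheres in $G$ are no larger than spheres in $\mathbb T$. This proves (i) and (16).

*Lower bound.* Let $v$ be regular, and now put
$$g=P_{T-L^2-1}\sum_{w\in N_{A_3T}(v)}\sigma_w,\qquad\zeta=\pi_H(\nabla_vg).$$
By (1), (5) and Lemma 4, $\zeta=e^{-(\gamma+o(1))T}$. Also $0\le\nabla_vg\le e^{CT}$.

Choose spins $\tau$ on $N_1(v)$ for which the conditional mean of $\nabla_vg$ is at least $\zeta$. By the Markov property we may take $\tau_v=-1$. Let $P^\tau$ be the dynamics with these spins frozen. By (3), the set
$$\mathcal N=\{\sigma:\ \sigma=\tau\text{ on }N_1(v),\ P^\tau_{L^2}\nabla_vg(\sigma)<\zeta/2\}$$
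has probability at most $e^{-p}$. By stationarity and Markov's inequality, $P_1(\sigma^{v,-},\mathcal N)=o(1)$ outside a negligible set of $\sigma$.

For such $\sigma$, couple the chains from $\sigma^{v,\pm}$. Require that, during $[0,1]$, $v$ does not ring and each neighbour rings exactly once, with a mark forcing its value in $\tau$. This has probability at least $c$. Require also that $N_1(v)$ has no rings during $[1,1+L^2]$. On these events the chains differ only at $v$. On all other events they are still ordered. Therefore
$$\sum_{w\in N_{A_3T}(v)}\nabla_vP_T\sigma_w(\sigma)\ge(c-o(1))\,e^{-(d+1)L^2}\zeta/2=e^{-(\gamma+o(1))T}.$$
Since $\sum_we_{vw}\le Ce^{-2T}$ and $\gamma\le1$, (17) follows. ∎

## 8. Proof of Theorem 1

**Upper bound.** Define
$$h^{(0)}=\alpha,\qquad h^{(j+1)}_v=h_0+\sum_wa_{vw}h^{(j)}_w.$$
These fields are positive and at most $\alpha$, and $\|h^{(j)}\|_\infty\le e^{-cTj}+2h_0$. Lemmas 11, 12 and 9(b) give
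$$\mu_{h^{(j)}}P_T\preceq_{\mathrm{negl}}\mu_{h^{(j+1)}}.$$
Treating regular and non-regular vertices separately, Lemma 12(i) gives
$$\|h^{(j+1)}\|_2\le q_+\|h^{(j)}\|_2+n^{o(1)}\big(e^{-cTj}+n^{-1/2}\big).$$

Take $J=\lceil(1+\varepsilon/2)t_n/T\rceil$. Then $q_+^J\sqrt n=n^{-\varepsilon/4+o(1)}$, so $\|h^{(J)}\|_2\le n^{-\eta}$ for some $\eta>0$ independent of $n$. Interpolating linearly between the two fields and using Lemma 9(a),
$$\|\mu_{h^{(J)}}-\mu_{h_0}\|_{TV}\le n^{o(1)}\|h^{(J)}\|_2=o(1).$$
By Proposition 10 and Lemma 6, $\nu_t\preceq_{o(1)}\mu^+$ for all $t\ge(1+\varepsilon)t_n$.

The event $\mathcal A=\{\sigma:M(\sigma)\ge0,\ \nu_t(\sigma)>\mu^+(\sigma)\}$ is increasing, because $\nu_t/\mu$ is increasing. Moreover,
$$\|\nu_t-\mu^+\|_{TV}=\nu_t(\mathcal A)-\mu^+(\mathcal A)+\nu_t(M<0).$$
For $t\le n$, the last term is negligible by Lemma 6, since $\nu_t\succeq\mu^+P_t$. This proves the upper bound.

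**Lower bound.** Put $\alpha_j=\alpha(q_-/2)^j$ and $z^{(0)}=0$. Define
$$z^{(j+1)}_v=\begin{cases}\min\big(1,\ q_-^{-1}\sum_wa_{vw}z^{(j)}_w\big)&\text{if $v$ is regular,}\\1&\text{otherwise.}\end{cases}$$
Now let $h^{(j)}=\alpha_j(1-z^{(j)})$ and $J=\lceil(1-\varepsilon)t_n/T\rceil$. By Lemma 12(i),
$$\|z^{(j+1)}\|_1\le e^{o(T)}\|z^{(j)}\|_1+n^{o(1)}.$$
So $\|z^{(j)}\|_1\le n^{o(1)}$ for $j\le J$. Also $\alpha_J=n^{-(1-\varepsilon)/2+o(1)}$. In particular, all the fields $h^{(j)}$ with $j\le J$ are positive.

Let $f_T$ correspond to $h^{(j)}$. By Lemmas 11 and 12, outside a negligible event, every regular $v$ satisfies
$$\nabla_v\log f_T\ge\alpha_j\Big(q_--\sum_wa_{vw}z^{(j)}_w\Big).$$
This gradient is always nonnegative, so $\nabla_v\log f_T\ge2h^{(j+1)}_v$ for every $v$. Lemma 6 gives $\mu^+\preceq_{2n^{-1/5}}\mu_{h^{(j)}}P_T$, so Lemma 9(c) applies. Starting from $\mu_\alpha\preceq\nu_0$ and iterating,
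$$\mu_{h^{(J)}}\preceq_{o(1)}\nu_{JT}.$$

Write $h=h^{(J)}$. For fields between $h^\flat$ and $h$, FKG gives $\operatorname{Cov}(\sigma_v,M)\ge\operatorname{Var}(\sigma_v)\ge c$. Hence
$$\mu_h(M)-\mu_{h^\flat}(M)\ge c\|h-h^\flat\|_1=n^{1/2+\varepsilon/2+o(1)}.$$
Under both measures, $M$ has variance at most $n^{1+o(1)}$ by Lemma 9(a).

Consider the increasing event that $M$ exceeds the midpoint of these two means. By Chebyshev's inequality, it has probability $1-o(1)$ under $\mu_h$, and hence under $\nu_t$ for every $t\le JT$. It has probability $o(1)$ under $\mu_{h^\flat}$, and hence under $\mu^+$. This proves the lower bound. ∎

**The variants.** Couple the chain above one started from $\mu^+$. By Lemmas 5(iii) and 6, it reaches $\{M\le0\}$ before time $n$ with negligible probability. Until then it coincides with the censored chain of [1], which reverses all spins whenever $M<0$. Spin-flip symmetry then also gives the statement for the equal mixture of all plus and all minus.

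The discrete-time laws have increasing densities and decrease stochastically with the number of updates. The number of rings by a time $t\asymp\log n$ is $(1+o(1))nt$ with high probability. Both stochastic comparisons above therefore transfer to discrete time, giving cutoff at $nt_n$ updates.
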